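\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sig{\operatorname{Sig}}
\newcommand\ord{\operatorname{ord}}
\newcommand\im{\operatorname{im}}
\newcommand\half{\tfrac12}
\newcommand\rt{\rtimes}
\newcommand\xc{\check x}

\title{Unitarizability for the Quaternionic Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be $Sp(p,q)$ or $SO^*(2n)$. We give a necessary and sufficient condition for an irreducible representation of $G$ to be unitarizable, with no restriction on the rank or on the infinitesimal character. It involves only reducibility data: parabolic induction with unitarizable representations of general linear groups must be multiplicity free, and certain sums of orders of poles of intertwining operators must be even.
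\end{abstract}

\maketitle

\section{Introduction}

The description of the unitary dual is among the oldest problems in the representation theory of reductive groups over local fields. For general linear groups it is solved, and the answer has the same form over all these fields (\cite{T1}, \cite{V2}, \cite{BR}). For the other classical groups, Tadi\'c proposed to deduce unitarizability from the reducibility of parabolic induction. He carried this out for $p$-adic groups in corank three \cite{T2}, and corank four is treated in \cite{LLW}. In arbitrary rank one knows the generic and the spherical unitary duals of split groups (\cite{LMT}, \cite{Ba2}) and the unitary duals of complex groups \cite{Ba1}. For $p$-adic groups one also knows the unitarizable representations of good parity \cite{AM} and of purely bad parity \cite{Lo}.

For real groups, the algorithm of \cite{ALTV} computes the signature of any given Hermitian representation. It does not say what distinguishes the unitarizable ones in a whole series of groups. Particularly little is known for the quaternionic series $Sp(p,q)$ and $SO^*(2n)$; see \cite{BS} for $Sp(n,1)$ and \cite{Mat} for representations induced from derived functor modules.

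The goal of this paper is to carry out Tadi\'c's proposal for these two series, in all ranks and for all representations. Exhaustion in \cite{T2} proceeds by elimination, which cannot be continued to high rank. Our argument is direct. The quaternionic groups have a feature that the other classical groups lack: the Stein complementary series of $\GL(n,\HH)$ come in two different lengths. Most of our technical work is caused by this.

By \cite[Theorem 16.10]{Kn} and the known unitary dual of $\GL(n,\HH)$, it is enough to consider representations with real infinitesimal character. We do so throughout. We use the notation $\times$ and $\rt$ for normalized parabolic induction. We put $M[s]=\nu^sM$, where $\nu$ is the reduced norm.

Let $F_k$ be the $k$-dimensional irreducible representation of $\HH^\times$ that is trivial on $\R_{>0}$. The \emph{Speh representations} $u$ are of two kinds. To each we attach a number $h=h(u)$ and a \emph{level} $\ell(u)$.
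\begin{itemize}
\item For $k\ge2$, $u(k,m)$ is the Langlands quotient of $F_k[\frac{m-1}2]\times F_k[\frac{m-3}2]\times\dots\times F_k[-\frac{m-1}2]$. Here $h=\half$ and $\ell=k+m$.
\item $a_b$ is the trivial representation of $\GL(b,\HH)$. Here $h=1$ and $\ell=2b+1$.
\end{itemize}
The Stein series $u[t]\times u[-t]$ ends at $t=h$, where it has two irreducible constituents $A_u$ and $B_u$:
\begin{align*}
A_{u(k,m)}&=u(k,m+1)\times u(k,m-1),&B_{u(k,m)}&=u(k+1,m)\times u(k-1,m),\\
A_{a_b}&=a_{b+1}\times a_{b-1},&B_{a_b}&=u(2,2b).
\end{align*}
Factors with $m=0$ or $b=0$ are omitted. The symbol $u(1,m)$ stands for $a_b[\half]\times a_b[-\half]$ if $m=2b$, and for $a_{b+1}\times a_b$ if $m=2b+1$.

A \emph{node} is a pair $\kappa=(u,t)$ with $0\le t<h(u)$. Put $\sigma_\kappa=u$ if $t=0$, and $\sigma_\kappa=u[t]\times u[-t]$ if $t>0$. The products of the $\sigma_\kappa$ are exactly the irreducible unitarizable representations of the groups $\GL(n,\HH)$.

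Let $M$ be an irreducible representation of $\GL(n,\HH)$ with contragredient $\check M$, and let $X$ be a representation of a classical group. We have the standard intertwining operator
$$K_{M;X}(s):M[s]\rt X\to\check M[-s]\rt X.$$
Let $o(M;X)$ be the order of its pole at $s=0$, and let $r_{M;X}$ be its leading coefficient there. The composite of $s^{o(M;X)}K_{M;X}(s)$ and $s^{o(\check M;X)}K_{\check M;X}(-s)$ is a scalar function. Let $d(M;X)\ge0$ be its order of vanishing at $0$.

We call $X$ \emph{clear} at $(u,t)$ if $r_{u[t];X}$ is invertible, when $t>0$, or scalar, when $t=0$. This is the case if $u[t]\rt X$ is irreducible. An irreducible $X$ is an \emph{edge} at $\kappa=(u,t)$ if it is not clear at $\kappa$, but is clear at all other nodes of level at most $\ell(u)+3$. Finally, for irreducible $Y$ we define the finite sum
\begin{equation}\label{c}
c(\kappa,Y)=d(u[h];Y)+\sum_{0<s<h-t}\big(o(A_u[s];Y)-o(B_u[s];Y)\big).
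\end{equation}
Modulo $2$, this counts the factors $u[t']$ of $Y$ with $t'>t$. Lemma \ref{effect} makes this precise for $t'$ in general position.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible representation of $Sp(p,q)$ or $SO^*(2n)$ with real infinitesimal character. Then $\pi$ is unitarizable if and only if the following hold for every product $\sigma$ of representations $\sigma_\kappa$.
\begin{enumerate}
\item[(a)] The representation $\sigma\rt\pi$ is multiplicity free.
\item[(b)] If a constituent $X$ of $\sigma\rt\pi$ is an edge at $\kappa=(u,t)$, then $c(\kappa,Y)$ is even for the constituents $Y$ of $u[t]\rt X$.
\end{enumerate}
\end{theorem}

For a given $\pi$, the proof of sufficiency uses only finitely many $\sigma$. No signature and no Hermitian form enters the criterion. We stress that the theorem is a criterion, and not a closed list of Langlands parameters like the one in \cite{T2}.

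The strategy is the following. After induction with a suitable $\sigma$, all constituents of $\sigma\rt\pi$ lie in Stein-type complementary series or at their ends, so they are unitarizable. One then has to remove $\sigma$. Ordinary unitary parabolic reduction does not apply, because the induction is reducible. Its replacement, Proposition \ref{descent}, is the heart of the paper. It reduces the problem to edges, and an edge is decided by a single parity.

Testing unitarizability by induction with Speh representations goes back to \cite{T1}, and it is the main tool of \cite{T2}, \cite{AM} and \cite{Lo}. Parity conditions like (b) appear in \cite{LMT} and \cite{Ba2}. Our use of leading coefficients of intertwining operators, and Lemma \ref{key}(i), are adapted from \cite{KKKO} and \cite{LM}. Reading relations like \eqref{T} below as cluster mutations is familiar from quantum affine algebras; see \cite{HL}.

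The contents are as follows. Section 2 fixes notation and Section 3 concerns general linear groups. Section 4 constructs $\sigma$. Section 5 proves the necessity of (a), and Section 6 proves the reduction principle. Section 7 interprets \eqref{c}, and Section 8 completes the proof.

\section{Notation and Preliminary Results}

Representations are smooth, of moderate growth and of finite length. Subrepresentations are closed and tensor products are completed. A constituent is an irreducible subquotient.

\subsection{General linear groups}
We call the $F_k[s]$, $s\in\R$, \emph{letters}. The Grothendieck ring $R$ is the polynomial ring in the letters. The \emph{line} of $F_k[s]$ is the class of $s+k/2$ in $\R/\Z$. More generally, the lines of a representation are the classes of the coordinates of its infinitesimal character.

Twisting by $g\mapsto w\,{}^t\bar g^{-1}w^{-1}$, with $w$ antidiagonal, is an exact functor $M\mapsto\check M$ which reverses products. On irreducible representations it gives the contragredient, which is also the Hermitian contragredient. Applying it to a statement gives the \emph{mirror image} of that statement. For irreducible $M$ and $N$, an irreducible representation is a quotient of $M\times N$ if and only if it embeds in $N\times M$. We say that $M$ and $N$ \emph{commute} if $M\times N$ is irreducible.

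We call $u[t]$ \emph{inner} if $|t|<h(u)$. We use three facts from \cite{V2} and \cite{BR}.
\begin{enumerate}
\item[(G1)] The products of the $\sigma_\kappa$ are irreducible, and they exhaust the irreducible unitarizable representations. Hence a product of inner representations is irreducible. After a small twist we see that this remains true if we also allow factors $u[h]$, or if we also allow factors $u[-h]$.
\item[(G2)] Each $u[t]$ is a prime element of $R$.
\item[(G3)] In $R$ we have
\begin{equation}\label{T}u[h]\times u[-h]=A_u+B_u.\end{equation}
\end{enumerate}
For $u(k,m)$, \eqref{T} is in \cite[\S14]{BR}. For $a_b$, apply the Jacquet--Langlands map of \cite{BR} to the identity for the Speh representation of $\GL(4b,\R)$ built on the lowest discrete series, and cancel $a_b\times a_b$; compare \cite{Sa}.

\subsection{Intertwining operators}
We fix a Witt tower of groups $Sp(p,q)$ or $SO^*(2n)$. These groups have compact Cartan subgroups, so all their irreducible representations with real infinitesimal character are Hermitian.

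Let $J_{M,N}(s):M[s]\times N\to N\times M[s]$ be the standard operator (\cite[Ch.~10]{W}). Let $o(M,N)$ be its order of pole at $0$, and let $r_{M,N}$ be its leading coefficient. The operators $J$ and $K$ are natural in both arguments. So a leading coefficient induces on a subquotient either the leading coefficient of that subquotient, if the orders agree, or zero, if the order drops. Up to twists, we have
\begin{gather}
J_{L,M\times N}=(1\times J_{L,N})(J_{L,M}\times1),\qquad
K_{M;N\rt X}=J_{N,\check M}\,(1\rt K_{M;X})\,J_{M,N},\label{fac}\\
K_{M\times N;X}(s)=(1\rt K_{M;X}(s))\,J_{M,\check N}(2s)\,(1\rt K_{N;X}(s)).\label{fac2}
\end{gather}
The composite $J_{N,M}(-s)J_{M,N}(s)$ is a scalar function $\gamma_{M,N}(s)$. It is multiplicative in $M$ and $N$, and it is inherited by subquotients. The same holds for $K$. If $M$ and $N$ commute, then $r_{M,N}$ is invertible and $o(M,N)+o(N,M)=-\ord_0\gamma_{M,N}$. If $M$ commutes with itself, then $r_{M,M}$ is a scalar.

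Factorization into operators of rank one gives the following. The operator $J_{M,N}$ is holomorphic at $0$ if, on each line, the Langlands exponents of $M$ are larger than those of $N$. It is holomorphic and invertible at $0$ if $M$ and $N$ share no line. The same is true of $K_{M;X}$ if $M$ lies on one line, which is not in $\half\Z/\Z$ and is not a line of $X$, up to sign.

We call $t$ \emph{generic} for $X$ if $t+\half\Z$ contains neither $0$ nor, up to sign, a coordinate of the infinitesimal character of $X$. Then $X$ is clear at every node $(u,t)$.

\subsection{Hermitian forms}
Write $\Sig$ for the signature character of a Hermitian form, and $[X]$ for the character of $X$ on a maximal compact subgroup. If $\sigma$ is unitarizable, the induced form on $\sigma\rt X$ has signature $\sigma\cdot\Sig X$, the induced character. It is definite if and only if the form on $X$ is definite.

For real $s$, the operator $K_{M;X}(s)$ defines a Hermitian form on $M[s]\rt X$. At a point $s_0$, the family has a Jantzen filtration. Its layer $0$ is the image of the leading coefficient, and its last nonzero layer has index $d(M[s_0];X)$. After normalization, the signatures on the two sides of $s_0$ are $\sum_j(\pm1)^j\Sig(\text{layer }j)$; see \cite[\S3]{V1}. In particular, if the form is definite on one side, then all constituents at $s_0$ are unitarizable. The same applies to $J$.

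A multiplicity free representation with a nondegenerate invariant form and Hermitian constituents is the orthogonal sum of its constituents. Indeed, an isotropic irreducible subrepresentation would occur twice.

\subsection{Two nonvanishing statements}

\begin{lemma}\label{key}
\textup{(i)} Let $M_2$ be irreducible, and let $f:L\to M_1\times M_2$ and $g:M_2\rt X\to L'$ be nonzero. Then $(1\rt g)(f\rt1)\ne0$. The same holds if $X$ is a representation of a general linear group and $\rt$ is replaced by $\times$.

\textup{(ii)} Let $X$ be irreducible and let $J_{M_1,M_2}$ be holomorphic at $0$. Let $S\subset M_2\rt X$ be nonzero and let $\mathcal Y\subset M_1\rt X$. If $J_{M_1,M_2}(0)$ maps $M_1\rt S$ into $M_2\rt\mathcal Y$, then $\mathcal Y=M_1\rt X$.
\end{lemma}

\begin{proof}
Given an induced representation, let $\bar U$ be the opposite unipotent radical. For $\varphi\in C_c^\infty(\bar U)$ and a vector $v$, let $\Phi(\varphi,v)$ be the function supported in the open cell that takes the value $\varphi(\bar n)v$ at $\bar n\in\bar U$. These functions generate the induced representation, even if $v$ only runs over a set with dense span.

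(i) Take $\xi\in\im f$ and $v\in X$. Restrict $\Phi(\varphi,\xi\otimes v)\in(\im f)\rt X$ to the subgroup on which $M_2\rt X$ lives, and apply a functional $\lambda$ on $M_1$. The open cell meets this subgroup in its own open cell. So we obtain $\Phi(\varphi',(\lambda\otimes1)\xi(1)\otimes v)$, where $\varphi'$ is the restriction of $\varphi$ and is arbitrary. If the composite vanishes, all these functions lie in $\ker g$. The vectors $(\lambda\otimes1)\xi(1)$ span a dense subspace of $M_2$, because $M_2$ is irreducible. Hence $g=0$.

(ii) Let $V_1,V_2$ be the isotropic spaces carrying $M_1,M_2$, and let $w$ be the permutation that interchanges them. Take $v\in M_1$ and $\xi\in S$, and apply $J$ to the right translate of $\Phi=\Phi(\varphi,v\otimes\xi)\in M_1\rt S$ by $w$. The restriction of the result to the subgroup on which $M_1\rt X$ lives is
$$g\mapsto\int\Phi(\bar ug)(1)\,d\bar u.$$
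Here $\bar u$ runs over the unipotent group that adds to $V_1$ a map into $V_2$, and $g$ acts trivially on $V_2$ and on its dual. The element $\bar ug$ lies in the open cell if and only if $g$ lies in the open cell of the subgroup. For each $g$ the integrand has compact support, so the integral computes the value of $J(0)$. After applying a functional $\lambda$ on $M_2$ we get $\Phi(\psi,v\otimes(\lambda\otimes1)\xi(1))$, where $\psi(\bar n)=\int\varphi(\bar u\bar n)\,d\bar u$ is arbitrary. These functions lie in $\mathcal Y$, and we conclude as in (i).
\end{proof}

Part (i) and \eqref{fac} give the following rules, together with their mirror images. For irreducible $L$,
\begin{equation}\label{add}o(L,M\times N)=o(L,M)+o(L,N).\end{equation}
If $M$ is a nonzero quotient of $Z\times W$, where $Z$ is irreducible and $r_{W,L}$ is invertible, then
\begin{equation}\label{head}o(M,L)=o(Z,L)+o(W,L).\end{equation}

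\section{Speh representations}

Write $A_u=u^+\times u^-$, where $u^+$ is the larger factor. Let $Z$ be the letter of $u[h]$ with the largest exponent. By the Langlands classification, $u[h]$ embeds in $u^-\times Z$, and $u^+$ is a quotient of $Z\times u[-h]$. By Lemma \ref{key}(i), $A_u$ is a quotient of $u[h]\times u[-h]$.

For a node $\kappa=(u,t)$ we use, in the rest of the paper, the notation
$$x=u[-t],\qquad \xc=u[t],\qquad y=u[2h-t],\qquad C=B_u[h-t],\qquad D=A_u[h-t].$$
We thus have an exact sequence
\begin{equation}\label{seq}0\to C\to y\times x\to D\to0.\end{equation}
When $u=a_b$ we write $v=u(2,2b)$. If moreover $t<\half$, we call $v[-t]$ \emph{exceptional} for $\kappa$. For the other nodes nothing is exceptional.

\begin{lemma}\label{comm}
Let $N$ be inner.
\begin{enumerate}
\item $D$ commutes with $N$. If $N$ is not exceptional, then $C$ commutes with $N$. If moreover $N\ne x$, then $y$ commutes with $N$.
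\item If $N\neq x$, then $o(C,N)=o(D,N)=o(y,N)+o(x,N)$.
\item $o(D,x)-o(C,x)$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The statement on $D$ follows from (G1). So does the statement on $C$, unless $u=a_b$ and $t<\half$. In that case $C$ is the representation $y$ of the node $(v,t)$, which we treat first.

Suppose that $C\times N$ is irreducible and $N\ne x$. Then $x\times y\times N$ has length two. If $y\times N$ were reducible, it would have a constituent $E$ with $x\cdot E=D\cdot N$ in $R$. This contradicts (G2).

(2) The second equality is \eqref{head}. If $N$ is not exceptional, then $r_{y\times x,N}$ is invertible, which gives the first.

Let $N$ be exceptional. Then $C\cdot N=P+P'$, where $P=A_v[\half-t]$ is a quotient of $C\times N$ and $P'=B_v[\half-t]$. Thus
$$x\cdot y\cdot N=D\cdot N+P+P',$$
and of these three irreducible terms only $P'$ is divisible by $x$. The operator $r_{C,N}$ is not invertible, by the proof of (3) below applied to $(v,t)$. Hence $y\times N$ is reducible, and it must have a constituent $E$ with $x\cdot E=D\cdot N+P$. The argument in (1) shows that $E$ commutes with $N$. So $r_{x\times E,N}$ is invertible, and $o(D\times N,N)=o(P,N)$. By \eqref{add} and \eqref{head}, this says that $o(D,N)=o(C,N)$.

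(3) The Stein series is unitarizable for $t<h$, and not for $t$ slightly larger than $h$. Both constituents at $t=h$ are unitarizable. So they lie in Jantzen layers $0$ and $n$, where $n=o(y,x)+o(x,y)+\ord_0\gamma_{y,x}$ is odd. By \eqref{head} and its mirror image,
$$o(D,x)=o(y,x)+o(x,x),\qquad o(x,C)=o(x,y)+o(x,x).$$
Since $x$ commutes with $C$ and with itself, we get
$$o(D,x)-o(C,x)=o(D,x)+o(x,C)+\ord_0(\gamma_{y,x}\gamma_{x,x})=n.\qedhere$$
\end{proof}

\begin{lemma}\label{laurent}
For every letter there is a product of inner representations whose product with that letter is a $\Z$-linear combination of products of representations $u[t]$ with $|t|\le h(u)$.
\end{lemma}

\begin{proof}
Up to the functor $M\mapsto\check M$, the letter lies on the line $z+\half$ for some $0\le z\le\half$. Consider the quiver with the following vertices:
$$u(k,m)[z]\ \ (k+m\text{ even}),\qquad u(k,m)[z-\half]\ \ (k+m\text{ odd}),\qquad a_b[z],\qquad a_b[z-1].$$
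Here $k\geq2$, and we call the first two kinds of vertices even and odd. At an even vertex $u(k,m)$ there are arrows from $u(k,m\pm1)$, and arrows to those $u(k\pm1,m)$ that are vertices. The remaining arrows are
$$u(2,2b)\to a_b[z],\quad u(2,2b)\to a_b[z-1],\quad a_b[z]\to u(2,2b\pm1),\quad a_b[z-1]\to a_{b\pm1}[z].$$

Let $I$ be the set of even vertices. Let $I'$ be the set of odd vertices together with the $a_b[z-1]$. Each of these sets consists of pairwise non-adjacent vertices, and at their vertices the exchange relations are twists of \eqref{T}. Mutation at $I'$ gives the opposite quiver. Mutation at $I$ gives the opposite quiver with $a_b[z]$ and $a_b[z-1]$ interchanged. In both cases the new seed is a twisted mirror image of a seed of the same shape. Alternating the two steps, we find that every $u[t]$ on our line is a cluster variable. In particular this holds for the letters.

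Each such variable involves only a finite part of the quiver. So, by the Laurent phenomenon \cite[Theorem 3.1]{FZ}, it is a Laurent polynomial in every seed. If $0<z<\half$, all vertices are inner and we are done. If $z=\half$, the vertices that are not inner form the set $I$, and if $z=0$ they form the set $I'$. Mutation at such a vertex interchanges $u[h]$ and $u[-h]$. Now use the Laurent property in all the seeds obtained by mutating at subsets of this set. It shows that the coefficient of a monomial with negative exponents at these vertices is divisible by the corresponding powers of the exchange polynomials. So the negative powers can be traded for positive powers of the mutated variables.
\end{proof}

\section{Clear representations}

Let $X$ be clear at $\kappa$. If $t>0$, put $e_\kappa(X)=o(x;X)$. If $t=0$, let $e_\kappa(X)$ be the leading term $\lambda s^{-o}$ of $K_{u;X}(s)$; we use additive notation in this case too. We say that two values are \emph{opposite} if they differ by an odd integer, when $t>0$, or by the factor $-1$, when $t=0$.

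\begin{lemma}\label{inherit}
Let $X$ be clear at $\kappa$, and let $M$ be irreducible and commute with $x$ and $\xc$. Then $M\rt X$ and all its constituents are clear at $\kappa$. They all have the invariant $e_\kappa(X)+e_\kappa(M)$, where $e_\kappa(M)$ depends only on $M$. Moreover $e_\kappa(x)=e_\kappa(\xc)$, and $e_\kappa(C)$ is opposite to $e_\kappa(D)$.
\end{lemma}

\begin{proof}
Use \eqref{fac}. For $t>0$ we get $e_\kappa(M)=o(x,M)+o(M,\xc)$. For $t=0$ we get $(-1)^{o(M,u)}$ times the leading term of $\gamma_{u,M}$. The last assertion follows from Lemma \ref{comm}, since $\gamma_{x,C}=\gamma_{x,D}$.
\end{proof}

\begin{lemma}\label{power}
Let $X$ be irreducible. If $t=0$ and $r_{u;X}$ is invertible, then all constituents of $u\rt X$ are clear at $\kappa$. In general, all constituents of a high power of $\sigma_\kappa$ induced with $X$ are clear at $\kappa$.
\end{lemma}

\begin{proof}
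Put $V=x\rt X$, $r=r_{x;X}$ and $r'=r_{\xc;X}$. Since $r_{x,x}$ is a scalar, \eqref{fac} gives, up to scalars,
\begin{equation}\label{rV}
r_{x;V}=r_{x,\xc}\,(1\rt r),\qquad r_{\xc;V}=(1\rt r')\,r_{\xc,x}.
\end{equation}
If $t=0$ and $r$ is invertible, then $r^2$ is a scalar. So $V$ is the sum of the eigenspaces of $r$, and \eqref{rV} shows that these are clear.

Suppose that $d(x;X)>0$, so that $rr'=0$. By \eqref{rV}, the order $o(x;\cdot)$ drops on $\ker r$, and the order $o(\xc;\cdot)$ drops on $V/\ker r$. So $d(x;\cdot)$ is smaller than $d(x;X)$ on every constituent of $V$. By \eqref{fac}, induction with an inner representation does not increase $d(x;\cdot)$. The lemma follows by induction.
\end{proof}

\begin{lemma}\label{neutral}
Let $0<t\le h(u)$, and let $X$ be Hermitian and clear at $(u,t')$ for all $t'<t$. Then $u[t']\rt X$ has signature $\pm u\cdot\Sig X$ for $0<t'<t$. If $X$ is unitarizable, so are all constituents of $u[t]\rt X$. If $u[t]\rt X$ is irreducible and unitarizable, then $X$ is unitarizable.
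\end{lemma}

\begin{proof}
Up to a scalar function, $K_{u;X}(s)$ is a continuous family of invertible operators on $[0,t)$, and it is the identity at $0$. If $u[t]\rt X$ is irreducible, this extends to $s=t$.
\end{proof}

\begin{proposition}\label{stable}
For every irreducible $\pi$ there is a product $\sigma$ of representations $\sigma_\kappa$ such that all constituents of $\sigma\rt\pi$ are unitarizable.
\end{proposition}

\begin{proof}
The representation $\pi$ is a quotient of a product of letters induced with a tempered representation $\tau$. By Lemma \ref{laurent} there is a product $\sigma_0$ of representations $\sigma_\kappa$ with the following property. Each constituent of $\sigma_0\rt\pi$ is a constituent of one of finitely many representations $M\rt\tau$, where $M$ is a product of representations $u[t]$ with $|t|\le h(u)$.

Let $\sigma_1$ be a high power of the product of the $\sigma_{(u,t)}$ with $t\in\half\Z$ and $u$ occurring in some $M$. The constituents of $\sigma_1\rt\tau$ are unitarizable. They are clear at all nodes of these $u$, by Lemmas \ref{inherit} and \ref{power}, since every $t\notin\half\Z$ is generic for them. Now induce with the factors of $M$ one at a time. By Lemmas \ref{neutral} and \ref{inherit}, the constituents keep both properties. So $\sigma=\sigma_0\times\sigma_1$ will do.
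\end{proof}

\section{Multiplicity one}

We split off the top letters of $C$. By the Langlands classification, $C$ is a quotient of $Z\times W$, where $Z$ and $W$ are as follows.
\begin{itemize}
\item If $u=u(k,m)$, then $Z=F_{k+1}[\frac m2-t]\times F_{k-1}[\frac m2-t]$ and $W=B_{u(k,m-1)}[-t]$.
\item If $u=a_b$ and $t>0$, then $Z=F_2[b+\half-t]$ and $W=u(2,2b-1)[\half-t]$.
\item If $u=a_b$ and $t=0$, then $Z=F_2[b+\half]\times F_2[b-\half]$ and $W=u(2,2b-2)$.
\end{itemize}
For $t>0$, similarly, $\xc$ is a quotient of $Z'\times W'$, where $Z'$ is its top letter and $W'=u^-[t-h]$. Then $C\times\xc$ is a quotient of $(Z\times Z')\times(W\times W')$.

All factors $u'[t']$ of $W$ and $W'$ are inner. We call the nodes $(u',|t'|)$, and recursively their predecessors, the \emph{predecessors} of $\kappa$. Give $u(k,m)$ the \emph{height} $m$, and give $a_b$ the height $2b-\half$. Predecessors have smaller height, and their level is at most $\ell(u)$. Their parameters lie in $\pm t+\half\Z$.

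We prove the next two statements together, by induction on the height. Thus we may use that $W\rt X$ and $W\times W'\rt X$ are irreducible whenever $X$ is irreducible and clear at the predecessors of $\kappa$.

\begin{lemma}\label{simple}
Let $X$ be irreducible and clear at the predecessors of $\kappa$.
\begin{enumerate}
\item Let $M=C$, or let $t>0$ and $M\in\{\xc,\,C\times\xc\}$. Then $M\rt X$ has a unique irreducible quotient. On this quotient
$$o(M;\cdot)=o(M;X)+o(M,M)+o(M,\check M).$$
On all other constituents, counted with multiplicity, $o(M;\cdot)$ is smaller.
\item For every nonzero $S\subset\xc\rt X$ we have $o(C;S)=o(C;X)+o(C,\xc)+o(\xc,\check C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(M,N)$ be $(M,\check M)$ with $M$ as in (1), or let it be $(C,\xc)$. We claim that
\begin{equation}\label{trans}
r_{M,N}(M\rt S)\not\subset N\rt\mathcal Y\quad\text{for all }0\ne S\subset N\rt X\text{ and }\mathcal Y\subsetneq M\rt X.
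\end{equation}
Write $M$ as a quotient of $Z_0\times W_0$, as above. By Lemma \ref{comm}(1) and its mirror image, $r_{W_0,N}$ is invertible. It carries $W_0\rt S$ to a nonzero subrepresentation of $N\rt(W_0\rt X)$, and $W_0\rt X$ is irreducible. On each line the exponents of $Z_0$ exceed those of $N$, so $J_{Z_0,N}$ is holomorphic at $0$. Now \eqref{trans} follows from Lemma \ref{key}(ii), applied to the preimage of $\mathcal Y$ in $Z_0\rt(W_0\rt X)$.

(1) Put $r=r_{M;X}$. The representation $M$ commutes with itself. So by \eqref{fac} and \eqref{trans}, the leading coefficient of $K_{M;M\rt X}$ is a multiple of $r_{M,\check M}(1\rt r)$. By naturality it maps $M\rt\mathcal Y$ into $\check M\rt\mathcal Y$, for every $\mathcal Y\subset M\rt X$. If $\mathcal Y$ is proper, \eqref{trans} then forces $r(\mathcal Y)=0$. So $\ker r$ is the unique maximal subrepresentation, and the order drops on it. The order does not drop on the quotient, by \eqref{trans} with $\mathcal Y=\ker r$.

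(2) Apply \eqref{trans} with $\mathcal Y=\ker r_{C;X}$, and use that $r_{\xc,\check C}$ is invertible.
\end{proof}

\begin{proposition}\label{two}
Let $X$ be irreducible and clear at the predecessors of $\kappa$. Put $V=x\rt X$.
\begin{enumerate}
\item If $X$ is clear at $\kappa$, then $V$ and $\sigma_\kappa\rt X$ are irreducible.
\item If $X$ is unitarizable, or if $\sigma_\kappa\rt X$ is multiplicity free, then all constituents of $V$ are clear at $\kappa$.
\item If $X$ is unitarizable and not clear at $\kappa$, then $V$ has length two, and the invariants $e_\kappa$ of its two constituents are opposite.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{inherit}, Lemma \ref{simple} applies to all constituents of $V$. Put $r=r_{x;X}$ and $e=e_\kappa$.

(2) If $t=0$, then $r$ is not nilpotent. Indeed, it is either self-adjoint for a positive form or an endomorphism of a semisimple multiplicity free representation. As $r^2$ is a scalar, Lemma \ref{power} applies. If $t>0$ and $Y$ is a constituent of $V$, then $\xc\rt Y$ is a subquotient of $\sigma_\kappa\rt X$. So it is semisimple. It has a unique irreducible quotient, so it is irreducible.

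Next we prove the following, assuming that all constituents of $V$ are clear at $\kappa$.

$(*)$ \emph{Let $L\subset\xc\rt X$ be nonzero and isomorphic to its Hermitian contragredient. If $e$ is constant on the constituents of $L$, then $L$ is irreducible.}

Call a constituent $Y$ of $V$ \emph{maximal} if $o(C;Y)$ has the value given in Lemma \ref{simple}(2). By \eqref{fac}, no larger value is possible. Let $Q$ be the irreducible quotient of $C\rt X$. By Lemma \ref{simple}(1), the constituents of $\xc\times C\rt X$ on which $o(C;\cdot)$ is largest are the irreducible quotients of the $C\rt Y$ with $Y$ maximal. By the same lemma and \eqref{fac}, they all lie in $\xc\rt Q$, with multiplicity.

Let $Y_0\subset L$ be irreducible. It is maximal, and by duality it is a quotient of $V$. By Lemma \ref{key}(i), the map $C\rt X\to y\rt V\to y\rt Y_0$ is nonzero. So $Q$ is a constituent of $y\rt Y_0$, and in the Grothendieck group
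$$\xc\rt Q\le C\rt Y_0+D\rt Y_0.$$
Let $Y$ be maximal with $e(Y)=e(Y_0)$. Since $e(C)\ne e(D)$, the quotient of $C\rt Y$ must occur in $C\rt Y_0$. But there the largest value of $o(C;\cdot)$ occurs only once. Hence $Y_0$ is the only irreducible subrepresentation of $L$, and it has multiplicity one. It is also a quotient of $L$, so $L=Y_0$. This proves $(*)$.

(1) For $t=0$, apply $(*)$ to $V$. For $t>0$, the representation $\xc\rt X$ is isomorphic to its Hermitian contragredient $V$. It has a unique irreducible quotient, of multiplicity one, so it is irreducible. The same then applies to $V$ in place of $X$.

(3) For $t=0$, apply $(*)$ to the two eigenspaces of $r$.

Let $t>0$, and let $S$ be the irreducible quotient of $\xc\rt X$. The sum $o(x;\cdot)+o(\xc;\cdot)$ is constant on the constituents of $V$, because they are clear. So by Lemma \ref{simple}(1), $S$ is the only constituent on which $e$ is minimal.

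The irreducible quotient $Q'$ of $C\times\xc\rt X$ is a quotient of $C\rt S$. For each constituent $Y$ of $V$, the representation $\xc\rt Y$ is a direct summand of $\sigma_\kappa\rt X$. By Lemma \ref{key}(i), $Q'$ is therefore a constituent of $y\times\xc\rt Y$. Inducing with $x$ and comparing invariants, we find that $e(C)+e(S)$ equals $e(C)+e(Y)$ or $e(D)+e(Y)$. So $e$ takes at most two values on the constituents of $V$, and these are opposite.

Put $L=\im r$. The positive form on $\xc\times x\rt X$ is defined by $r_{\xc,x}$, and $L$ is the annihilator of $\ker r$. So the orthogonal complement of $\xc\rt\ker r$ is $r_{x,\xc}(x\rt L)$. By \eqref{rV}, this is the image of $r_{x;V}$, whose kernel is $x\rt\ker r$. By positivity, $r_{x;V}$ induces an isomorphism on the quotient $V/\ker r\cong L$. Hence $e$ is constant on the constituents of $L$, and it is smaller on those of $\ker r\neq0$. It follows that $\ker r=S$, and $L$ is irreducible by $(*)$.
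\end{proof}

\begin{corollary}\label{free}
If $\pi$ is irreducible and unitarizable, then $\sigma\rt\pi$ is multiplicity free for every product $\sigma$ of representations $\sigma_\kappa$.
\end{corollary}

\begin{proof}
We may enlarge $\sigma$ so that its set of nodes is closed under predecessors. Induce with the factors in order of increasing height. By Proposition \ref{two}, at each step a summand either stays irreducible or splits into two summands with different invariants $e_\kappa$. By Lemma \ref{inherit}, the later steps preserve this difference.
\end{proof}

\section{Unitary parabolic reduction in the reducible case}

\begin{proposition}\label{descent}
Let $X$ be irreducible and clear at the predecessors of $\kappa$. Let $N$ be a product of representations $\sigma_{\kappa'}$ with $\kappa'\ne\kappa$. Suppose that $N\times\sigma_\kappa\rt X$ is multiplicity free, and that all constituents of $\sigma_\kappa\rt X$ and of $N\rt X$ are unitarizable. Then $X$ is unitarizable.
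\end{proposition}

\begin{proof}
Write $\sigma=\sigma_\kappa=x\times x'$, where $x'$ is $\xc$ or is absent. Both $\sigma\rt X$ and $N\rt X$ are orthogonal sums of irreducible representations, and the induced form is definite on each summand. Let $E$ and $E'$ be the involutions which act on each summand by the sign of the form. We have to show that $E=\pm1$.

The operator $r_{\sigma,N}$ is a multiple of an isometry. Both $1\rt E'$ and $1\rt E$ are the sign involution of a multiplicity free representation. Hence
$$r_{\sigma,N}\,(1\rt E')=(1\rt E)\,r_{\sigma,N}\quad\text{on }\sigma\times N\rt X.$$

Let $\iota:C\times x'\to y\times\sigma$ and $p:y\times\sigma\to D\times x'$ be the maps given by \eqref{seq}. Put
$$\phi=p\,(1\rt E)\,\iota:\ C\times x'\rt X\longrightarrow D\times x'\rt X.$$
Consider the operator
$$\rho=(r_{y,N}\times1)(1\times r_{\sigma,N}):\ y\times\sigma\times N\to N\times y\times\sigma.$$
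After induction with $X$, it intertwines $E'$ with $E$, because $r_{y,N}$ does not involve the factors on which $E$ acts. By Lemma \ref{comm}(2) and \eqref{add}, $\rho$ restricts to the nonzero operator $r_{C\times x',N}$. Since $E'$ commutes with $\iota$, and $p\iota=0$, we get
$$(1\rt\phi)\,r_{C\times x',N}=0.$$
By Lemma \ref{key}(i), $\phi=0$.

Thus $1\rt E$ preserves the subrepresentation $C\times x'\rt X$ of $y\times\sigma\rt X$. This subrepresentation is indecomposable, by Lemma \ref{simple}(1). So one of the idempotents $\half(1\pm E)$ vanishes on it. By Lemma \ref{key}(i) again, that idempotent is zero.
\end{proof}

\section{Beyond the ends of complementary series}

Fix $u$, and put $A=A_u$ and $B=B_u$. Let $Y$ be irreducible, unitarizable, and clear at all nodes of level at most $\ell(u)+3$. For a unitarizable $M$, let $F_M(s)$ be the form on $M[s]\rt Y$ defined by $K_{M;Y}(s)$ and the positive forms. Below, $s\in(0,h)$ is generic for $Y$, and $c_s$ denotes the number \eqref{c} with $h-t$ replaced by $s$.

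Take $U=u[h-\epsilon]\times u[-h+\epsilon]$, with $\epsilon>0$ small. We compute the signature of $F_U(s)$ in two ways. As $\epsilon\to0$, the positive form on $U$ degenerates to the positive forms on $A$ and $B$, while $K_{U;Y}(s)$ stays holomorphic and invertible. On the other hand, $U[s]\rt Y$ is obtained from $u[h+s-\epsilon]\rt Y$ by induction with $u[s-h+\epsilon]$. Lemma \ref{neutral} applies to this induction, by Lemmas \ref{comm}(1) and \ref{inherit}. Normalizing the operators for $A$ and $B$ by restriction from $U$, we obtain
\begin{equation}\label{pattern}
u\cdot\Sig F_u(h+s)=\omega\,\big(\Sig F_A(s)+\Sig F_B(s)\big).
\end{equation}
By \eqref{fac}, $\omega$ is the sign of the definite form $F_u(s-h)$, times a sign that does not depend on $Y$.

As long as the factors of $A[s]$ and $B[s]$ are inner, $A[s]\rt Y$ and $B[s]\rt Y$ are irreducible and unitarizable, by Proposition \ref{two}(1) and Lemma \ref{neutral}. Let $\varepsilon_A(s)$ and $\varepsilon_B(s)$ be the signs of the two forms. This defines $\varepsilon_A(s)$ and $\varepsilon_B(s)$, except that $\varepsilon_B(s)$ is missing when $u=a_b$ and $s>\half$.

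In that case $B=v$, and \eqref{pattern} for $v$ gives
\begin{equation}\label{vsign}
v\cdot\Sig F_v(s)=\varepsilon_B(s)\,[A_v\rt Y]\pm[B_v\rt Y]
\end{equation}
for some sign $\varepsilon_B(s)$. This sign is well defined. Indeed, $A_v\rt Y$ and $B_v\rt Y$ are irreducible and the discrete parts of their Langlands data differ, so their lowest $K$-types differ. Whenever $F_v(s)$ is definite, \eqref{vsign} holds with $\varepsilon_B(s)$ equal to its sign.

\begin{lemma}\label{parity}
We have $\varepsilon_A(s)\varepsilon_B(s)=(-1)^{c_s}$. If $c_s$ is even and $F_B(s)$ is definite, then $F_u(h+s)$ is definite.
\end{lemma}

\begin{proof}
The second assertion follows from the first and \eqref{pattern}.

The representation $u[-h]\times u[h]\rt Y$ has length two, so $u[h]\rt Y$ has length at most two. Its constituents lie in the Jantzen layers $0$ and $d(u[h];Y)$. The form $F_u$ is definite just below $h$. So it is definite just above $h$ if and only if $d(u[h];Y)$ is even. By \eqref{pattern}, this proves the first assertion for small $s$.

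It remains to show that $\varepsilon_M$, for $M=A$ or $B$, changes at a point $s_0$ exactly when $o(M[s_0];Y)$ is odd. This is clear if $r_{M[s_0];Y}$ is invertible. Otherwise $M=v$ and $s_0\ge\half$. The representation $v[s_0-1]\times v[s_0]\rt Y$ has the two constituents $A_v[s_0-\half]\rt Y$ and $B_v[s_0-\half]\rt Y$. Therefore $v[s_0]\rt Y$ has two constituents, its layer $0$, say $Y_0$, and one other, say $Y_1$. Induction with $v[s_0-1]$ takes each of them to an irreducible unitarizable representation. By Lemma \ref{neutral}, both are unitarizable.

Now $A_v[s_0-\half]$ embeds in $v[s_0-1]\times v[s_0]$, and $Y_0$ is a quotient of $v[s_0]\rt Y$. By Lemma \ref{key}(i),
$$v[s_0-1]\rt Y_0\cong A_v[s_0-\half]\rt Y.$$
So, on either side of $s_0$, the sign $\varepsilon_B$ in \eqref{vsign} is the sign with which $Y_0$ contributes to $\Sig F_v$. This sign changes by $(-1)^{o(v[s_0];Y)}$.
\end{proof}

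\begin{lemma}\label{effect}
Let $\kappa=(u,t)$.
\begin{enumerate}
\item Let $Y$ be as above, and let $u'[t']$ be inner, with $t'>0$ generic for $Y$. Then $u'[t']\rt Y$ satisfies the same assumptions as $Y$. The difference $c(\kappa,u'[t']\rt Y)-c(\kappa,Y)$ is odd if and only if $u'=u$ and $t'>t$.
\item Let $X$ be an edge at $\kappa$, and suppose that the constituents $Y$ of $x\rt X$ are unitarizable and clear at $\kappa$. Then the parity of $c(\kappa,Y)$ is the same for all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim follows from Lemma \ref{inherit}, Lemma \ref{neutral} and Proposition \ref{two}(1). By \eqref{fac}, the term $d(u[h];\cdot)$ does not change, and $o(M[s];\cdot)$ increases by
$$o(M[s],u'[t'])+o(M[s],u'[-t'])$$
for $M=A,B$. Indeed, for each $s$ at most one of the three factors in \eqref{fac} has a non-invertible leading coefficient. Now apply parts (2) and (3) of Lemma \ref{comm} to the node $(u,h-s)$.

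(2) Take $s$ slightly smaller than $h-t$, so that $c_s=c(\kappa,Y)$. By Lemma \ref{parity} it is enough to see that $\varepsilon_A(s)$ and $\varepsilon_B(s)$ do not depend on $Y$. By \eqref{pattern}, they are determined by the signs of definite forms $F_M(s')$. Here $M$ is $A$ or $B$, or else $A_v$ or $v$ in the case \eqref{vsign}, and $M[s']$ has inner factors.

The representation $X$ is clear at all nodes of the factors of such an $M$. By \eqref{fac} and \eqref{fac2}, the operator $K_{M;x\rt X}$ has an invertible leading coefficient at every point between $0$ and $s'$, and a scalar one at $0$. (For the factor $a_b[\half]\times a_b[-\half]$, the two outer terms of \eqref{fac2} are inverse to each other up to a scalar, and the middle term is a scalar.) So the sign of $F_M(s')$ is the same for all $Y$.
\end{proof}

\section{Conclusion}

\begin{proposition}\label{edge}
Let $X$ be an edge at $\kappa$ such that $\sigma\rt X$ is multiplicity free for all products $\sigma$ of representations $\sigma_{\kappa'}$. Suppose that all constituents of $\sigma_\kappa\rt X$ are unitarizable. Then $X$ is unitarizable if and only if $c(\kappa,Y)$ is even for the constituents $Y$ of $x\rt X$.
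\end{proposition}

\begin{proof}
By Proposition \ref{two}(2) and Lemma \ref{inherit}, each $Y$ is clear at all nodes of level at most $\ell(u)+3$. Each $Y$ is unitarizable: this is the hypothesis if $t=0$, and it follows from Lemma \ref{neutral} if $t>0$.

Suppose that all $c(\kappa,Y)$ are even. We claim that every constituent $Q$ of $D\rt X$ is unitarizable. By \eqref{seq}, $Q$ is a constituent of some $y\rt Y$. Let $s$ tend to $h-t$ from below. If $F_B(s)$ is definite, then $F_u(h+s)$ is definite by Lemma \ref{parity}, and the claim follows.

Otherwise $u=a_b$ and $t<\half$, and $c((v,t),Y)$ is odd by Lemma \ref{parity} for $v$. Choose a generic $t'\in(t,\half)$ and replace $Y$ by $v[t']\rt Y$. By Lemma \ref{effect}(1), this changes the parity at $(v,t)$ and not the parity at $\kappa$. So $F_B(s)$ becomes definite, and $v[t']\rt Q$ is unitarizable. It is irreducible, and $Q$ is clear at all nodes of $v$. By Lemma \ref{neutral}, $Q$ is unitarizable. The claim is proved.

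The representations $Q$ are clear at all nodes of $u^+$ and $u^-$. By Lemmas \ref{neutral} and \ref{inherit}, all constituents of $\check D\times D\rt X$ are therefore unitarizable. If $t>0$, put $N=\check D\times D$. If $t=0$, put $N=B_{u^+}\times B_{u^-}$, which is a constituent of $\check D\times D$ by \eqref{T}. In both cases $N$ is a product of representations $\sigma_{\kappa'}$ with $\kappa'\ne\kappa$, and the constituents of $N\rt X$ are unitarizable. By Proposition \ref{descent}, $X$ is unitarizable.

Conversely, let $X$ be unitarizable, and suppose that some $c(\kappa,Y)$ is odd. Then all of them are odd, by Lemma \ref{effect}(2). Take a generic $t'$ slightly larger than $t$, and put $X'=u[t']\rt X$. This is an edge at $\kappa$, and it satisfies the hypotheses of the proposition. (Multiplicity one follows from that of $\sigma\times\sigma_{(u,t')}\rt X$.) By Lemma \ref{effect}(1) its parities are even. So $X'$ is unitarizable, by the first part of the proof.

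However, by Proposition \ref{two}(3), $\sigma_\kappa\rt X$ is the sum of two summands with opposite invariants $e_\kappa$. It is clear at $(u,t'')$ for $t''<t$. Hence $K_{u;\sigma_\kappa\rt X}(t')$ is definite on each of the two summands, with opposite signs. So the form induced from $X'$ on $\sigma_\kappa\rt X'$ is indefinite. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi$ be unitarizable. Then (a) is Corollary \ref{free}. All constituents of the representations $\sigma\rt\pi$ are unitarizable, so (b) follows from Proposition \ref{edge}.

Now assume (a) and (b). Take $\sigma$ as in Proposition \ref{stable}. Let $\kappa_1,\dots,\kappa_n$ be its nodes together with their predecessors, listed without repetition in order of increasing height. Let $\mathcal X_j$ be the set of constituents of $\sigma_{\kappa_j}\times\dots\times\sigma_{\kappa_1}\rt\pi$. By (a), Proposition \ref{two}(2) and Lemma \ref{inherit}, the members of $\mathcal X_j$ are clear at $\kappa_1,\dots,\kappa_j$. We show by descending induction on $j$ that they are unitarizable. The case $j=0$ is the theorem.

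Let $X\in\mathcal X_n$. By Proposition \ref{two}(1), $\sigma\rt X$ is irreducible. It is unitarizable by the choice of $\sigma$. Hence $X$ is unitarizable.

Let $X\in\mathcal X_{j-1}$ and $\kappa=\kappa_j=(u,t)$. By the inductive hypothesis, the constituents of $\sigma_\kappa\rt X$ are unitarizable. There are only finitely many nodes $\kappa'\ne\kappa$ of level at most $\ell(u)+3$ whose parameter is not generic for $X$. Let $N$ be a high power of the product of the corresponding $\sigma_{\kappa'}$.

Let $X^*$ be a constituent of $N\rt X$. By Lemmas \ref{inherit} and \ref{power}, $X^*$ is clear at all nodes of level at most $\ell(u)+3$ other than $\kappa$. The constituents of $\sigma_\kappa\rt X^*$ are unitarizable, because they occur in $N\rt(\sigma_\kappa\rt X)$. If $X^*$ is clear at $\kappa$, then $\sigma_\kappa\rt X^*$ is irreducible, so $X^*$ is unitarizable. If not, $X^*$ is an edge, and it is unitarizable by (b) and Proposition \ref{edge}.

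Thus all constituents of $N\rt X$ are unitarizable. By Proposition \ref{descent}, so is $X$.
\end{proof}

\subsection*{A conjecture}
The integral infinitesimal characters of our groups play the role of the critical points of \cite{T2}, and of the good parity case of \cite{AM}. For them we expect the parity condition to be superfluous. We have not proved this.

\begin{conjecture}
Suppose that the coordinates of the infinitesimal character of $\pi$ are integers. Then condition \textup{(a)} implies condition \textup{(b)}, and it holds if and only if $\pi$ belongs to an Arthur packet.
\end{conjecture}

\end{document}
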